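\documentclass{amsart}
\usepackage{fullpage,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\ord}{\mathrm{ord}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}

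\begin{document}

\title{A local--global principle for Weil polynomials, and relative class numbers of function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a local--global principle for any family of abelian varieties dominating $\calA_g$: in large characteristic, the number of members over $\FF_q$ with a given Weil polynomial is governed, for almost all Weil polynomials, by congruence conditions alone. For Prym varieties we treat every odd characteristic. We find that for $2 \leq g \leq 5$, almost every isogeny class of dimension $g$ contains the Prym variety of an \'etale double covering of a curve of genus $g+1$; for $3 \leq g \leq 5$, almost every integer near the center of the Hasse--Weil interval is the relative class number of such a covering. The proofs average over Hecke correspondences, using Chai's theorem on the density of ordinary Hecke orbits.
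\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the \emph{inverse problem for Weil polynomials}: given a family of abelian varieties over a finite field, decide which isogeny classes it meets and how often. An instance of this problem is the last step in Kedlaya's solution of the relative class number one problem \cite{kedlaya}, where \'etale double coverings of curves of genus 6 and 7 over $\FF_2$ with prescribed Weil polynomials are found by exhaustive search. We consider large finite fields instead, and give an asymptotic solution for families which dominate the moduli space of abelian varieties. These include the Prym varieties of \'etale double coverings in genus up to 6.

To state the results, fix $g \geq 2$, put $d = g(g+1)/2$, and let $\calA = \calA_g$ be the moduli stack of principally polarized abelian varieties of dimension $g$. Let $q$ be a power of a prime $p$. We identify an isogeny class over $\FF_q$ with its Weil polynomial $f$. By DiPippo--Howe \cite[Theorem~1.2]{dipippo-howe}, the number of isogeny classes of dimension $g$ is
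\begin{equation} \label{eq:DH}
v_g \left(1 - \tfrac{1}{p}\right) q^{d/2} + O(q^{(d-1)/2}), \qquad v_g = \frac{2^g}{g!} \prod_{j=1}^g \left( \frac{2j}{2j-1} \right)^{g+1-j},
\end{equation}
and all but $O(q^{(d-1)/2})$ of them are ordinary. Points of stacks are always counted with weight $1/\#\Aut$. For a stack $V$ over $\calA$, let $n_V(f)$ be the number of $\FF_q$-points of $V$ whose abelian variety lies in the class $f$, and put $m(f) = n_{\calA}(f)$. For simple ordinary classes, $m(f)$ is given by a product of local densities \cite{aagg}.

Let $\calR$ be the stack over $\ZZ[1/2]$ of \'etale double coverings $C' \to C$, where $C, C'$ are smooth, projective and geometrically connected and $C$ has genus $g+1$. The Prym variety defines a map $\calR \to \calA$. Its Weil polynomial $f$ is the quotient of those of $C'$ and $C$, and $f(1)$ is the relative class number of the extension of function fields.

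\begin{theorem} \label{T:prym}
For $2 \leq g \leq 5$, there exists $\delta > 0$ such that the following statements hold for all odd $q$.
\begin{enumerate}
\item[(a)]
All but $O(q^{d/2-\delta})$ isogeny classes of dimension $g$ over $\FF_q$ contain the Prym variety of an \'etale double covering of a smooth curve over $\FF_q$. In particular, these Prym varieties have $v_g(1-1/p)q^{d/2} + O(q^{d/2-\delta})$ distinct Weil polynomials.
\item[(b)]
For all but $O(q^{d/2-\delta})$ classes $f$, we have $n_{\calR}(f) = q^{3g-d}\, m(f)\,(1 + O(q^{-\delta}))$.
\item[(c)]
If $g \geq 3$, then all but $O(q^{g-1/2-\delta})$ of the integers $n$ with $|n - q^g| \leq \frac14 q^{g-1/2}$ are relative class numbers of purely geometric unramified quadratic extensions of function fields of genus $g+1$ over $\FF_q$.
\end{enumerate}
\end{theorem}

The substantial case is $g=5$. There the Prym map has degree 27 \cite{donagi-smith}, so that in large characteristic a positive proportion of the points of $\calA(\FF_q)$ are \emph{not} Prym varieties over $\FF_q$. One must show that these points rarely fill out an isogeny class. This turns out to be a general phenomenon.

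By a \emph{dominant family}, we mean a smooth separated Deligne--Mumford stack $V$ of finite type over a dense open subscheme of $\Spec \ZZ$, with geometrically irreducible fibers, together with a morphism $V \to \calA$ which is dominant in characteristic 0. We write $d+e$ for the dimension of $V_\QQ$. The image $\Gamma_V$ of $\pi_1(V_\CC)$ in $\Sp_{2g}(\ZZ)$ has finite index, so it is a congruence subgroup \cite{bms}. It corresponds to a finite \'etale cover $\calY \to \calA$ through which $V$ factors; being canonical, this cover is defined over $\QQ$, and hence away from finitely many primes. In other words, $\calY$ parametrizes the level structures which every member of $V$ is forced to carry. Our main result says that these account for everything.

\begin{theorem}[Local--global principle] \label{T:main}
Let $V$ be a dominant family, with $g \geq 2$ arbitrary. There exist $p_0$ and $\delta > 0$ such that the following statements hold for all $q$ of characteristic $p \geq p_0$.
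\begin{enumerate}
\item[(a)]
We have $\sum_f |n_V(f) - q^e n_{\calY}(f)| = O(q^{d+e-\delta})$.
\item[(b)]
If $\Gamma_V = \Sp_{2g}(\ZZ)$, then all but $O(q^{d/2-\delta})$ isogeny classes $f$ contain a member of $V(\FF_q)$ and satisfy $n_V(f) = q^e m(f) (1 + O(q^{-\delta}))$.
\end{enumerate}
\end{theorem}

For generically finite $V$, this is a Chebotarev density theorem inside individual isogeny classes. For example, let $\theta$ be a rational function on $\calA_\QQ$ with a zero of odd order along some divisor. Applying (b) to $y^2 = \theta$ shows that in almost every isogeny class, $\theta$ takes square values asymptotically half of the time.

Complete solutions of the inverse problem are known in a few small cases, notably for Jacobians of genus 2 \cite{hnr}. For Prym varieties, Perret \cite{perret} and Aubry--Haloui \cite{aubry-haloui} bound the number of rational points, and the latter determine the extreme values in dimension 2. For general families, the sieve methods of Chavdarov \cite{chavdarov} and Kowalski \cite{kowalski} control Weil polynomials modulo small primes; they do not isolate a single isogeny class, which occupies only about $q^{d/2}$ of the $q^d$ points of $\calA$. Shankar--Tsimerman \cite{shankar-tsimerman} study intersections of isogeny classes with subvarieties over $\overline{\FF}_p$, using additive combinatorics in the case of products of elliptic curves.

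Our approach is to compare an abelian variety with its quotients by rational Lagrangian subgroups of prime level. These stay in the same isogeny class, but we show that their fibers in $V$ behave independently of one another, apart from level structures. The geometric input is Chai's theorem \cite{chai} that ordinary Hecke orbits are dense. We then use a second moment argument in the manner of Tur\'an, and a lower bound of Howe \cite{howe} on the size of isogeny classes. To reach small odd characteristics in Theorem~\ref{T:prym}, we use the fiber of the Prym map over the intermediate Jacobian of a cubic threefold. See \S\ref{sec:overview} for an outline and \S\ref{sec:higher} for the limits of the method.

Throughout, implied constants may depend on $g$ and $V$, but not on $p$ or $q$.

\section{The structure of Hecke correspondences}
\label{sec:hecke}

We collect here some facts about $\calA$; see \cite[Chapters IV, V]{faltings-chai} for the foundations. In characteristic $p$, the stack $\calA$ is smooth and geometrically irreducible, and for $n$ prime to $p$ its geometric monodromy on $n$-torsion is $\Sp_{2g}(\ZZ/n\ZZ)$. In particular, the geometric generic abelian variety has endomorphism ring $\ZZ$. We write $\calA^\ord$ for the ordinary locus. Its complement is a geometrically irreducible divisor \cite[Theorem~3.1]{chai-oort}.

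Take $\nu \in \{3,4\}$ and work over $\ZZ[1/\nu]$; one of the two choices is available for each $p$. Let $S$ be the moduli scheme in which we add a symplectic similitude $(\ZZ/\nu\ZZ)^{2g} \cong A[\nu]$, so that $\calA = [S/\Gamma]$ for $\Gamma = \GSp_{2g}(\ZZ/\nu\ZZ)$. We fix a projective embedding of the minimal compactification $S^*$ by a power of the Hodge line bundle. In each fiber, $S^* \setminus S$ has codimension $g \geq 2$.

For a prime $\ell \neq p$, let $\calT_\ell$ be the stack of pairs $(A,L)$ with $L \subset A[\ell]$ a Lagrangian subgroup. The quotient $A/L$ is principally polarized, and we call it an \emph{$\ell$-neighbor} of $A$. The forgetful map $\calT_\ell \to \calA$ is finite \'etale of degree $\prod_{i=1}^g (\ell^i+1) \leq 2^g \ell^d$. The involution $(A,L) \mapsto (A/L, A[\ell]/L)$ exchanges it with the map $(A,L) \mapsto A/L$. We also put $\calT_1 = \calA$.

For $m, n$ each equal to 1 or a prime other than $p$, put $\calT_{m,n} = \calT_m \times_{\calA} \calT_n$. By Witt's theorem, $\calT_{m,n}$ is geometrically irreducible unless $m = n > 1$. In that case it has $g+1$ geometric components, indexed by the dimension of the intersection of the two subgroups.

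\begin{lemma} \label{L:chai}
Let $B$ be a proper closed subset of $\calA^\ord_{\overline{\FF}_p}$ and let $\ell \neq p$ be a prime. Suppose that for each $A \in B$, every $\ell$-neighbor of an $\ell$-neighbor of $A$ lies in $B$. Then $B$ is empty.
\end{lemma}
\begin{proof}
Suppose that $A \in B$. The $\ell$-power Hecke orbit of $A$ consists of those $A'$ admitting an isogeny from $A$ which multiplies the polarization by a power of $\ell$. By the Cartan decomposition of $\GSp_{2g}(\QQ_\ell)$, each such $A'$ is joined to $A$ by a chain of $\ell$-neighbors. Hence the orbit lies in the union of $B$ and its image under the finite correspondence $\calT_\ell$, which is a proper closed subset. This contradicts Chai's theorem that the $\ell$-power Hecke orbit of an ordinary point is Zariski dense \cite[Theorem~2]{chai}.
\end{proof}

\section{Covers attached to a family}
\label{sec:covers}

We now replace a dominant family $V$ by a pair of finite covers.

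\begin{defn} \label{D:covers}
Work over $\QQ$, or over $\FF_p$ for a prime at which $V \to \calA$ is dominant. Over a sufficiently small dense open substack $U \subset \calA$, there is a factorization
\[
V_U \to X \to U
\]
with $X \to U$ finite \'etale and with the fibers of $V_U \to X$ geometrically irreducible of dimension $e$. (On each component of $V \times_\calA S$, take the separable algebraic closure of the function field of $S$; then shrink and divide by $\Gamma$.) We spread out the factorization over $\QQ$ and use it for all large $p$. For the finitely many other primes we make separate choices.

In characteristic $p$, let $F$ be a geometric fiber of $X \to U$, put $U^\ord = U \cap \calA^\ord$, and let
\[
I = \ker\left( \pi_1(U^\ord_{\overline{\FF}_p}) \to \pi_1(\calA^\ord_{\overline{\FF}_p}) \right).
\]
Let $X \to Y \to U$ be the intermediate cover with geometric fiber $F/I$. It is the largest intermediate cover whose restriction to $U^\ord$ extends to a finite \'etale cover of $\calA^\ord$, and it is defined over $\FF_p$.
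\end{defn}

\begin{lemma} \label{L:large p}
For all large $p$, the cover $Y$ is the restriction of $\calY$ to $U$.
\end{lemma}
\begin{proof}
In characteristic 0, $\calY_U$ is the largest intermediate cover which extends to a finite \'etale cover of $\calA$. For large $p$, the geometric monodromy group of $X \to U$ is the same permutation group as in characteristic 0, as one sees by spreading out the geometric components of the fiber powers of $X$. Thus the intermediate covers in characteristic $p$ are the reductions of the finitely many intermediate covers over $\overline{\QQ}$.

Let $Y'$ be one of the latter which is not a quotient of $\calY_U$. By purity, the normalization of $\calA$ in $Y'$ is branched along a nonempty divisor $B$. For large $p$, the formation of the normalization and of $B$ commutes with reduction. It suffices to show that the reduction $B_p$ contains an ordinary point. If it does not, then it equals the irreducible nonordinary locus. Its preimage under $E \mapsto E^g$ is then the set of supersingular elliptic curves, which is finite of size at least $\lfloor p/12 \rfloor$. But the finite fibers of a fixed morphism of finite type have bounded size, so this is impossible for large $p$.
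\end{proof}

For Prym varieties we can remove the restriction on $p$.

\begin{lemma} \label{L:prym}
Suppose that $2 \leq g \leq 5$. Then $V = \calR$ is a dominant family with $d+e = 3g$. For every odd $p$, the map $\calR_{\FF_p} \to \calA_{\FF_p}$ is dominant and $Y = U$.
\end{lemma}
\begin{proof}
We first recall Beauville's proper version of the Prym map \cite{beauville}, in a form valid over $\ZZ[1/2]$. Let $\overline{\calR}$ be the stack of connected balanced admissible double coverings. It is smooth and proper over $\ZZ[1/2]$ of relative dimension $3g$, and $\calR$ is dense in each fiber \cite{acv}. Since $\calR_\CC$ is irreducible, all fibers are geometrically irreducible.

Let $\sigma$ be the covering involution. As 2 is invertible, the identity component $P$ of the fixed locus of $-\sigma$ on $\Pic^0(C')$ is a semiabelian scheme over $\overline{\calR}$. Let $\calR^+$ be the open locus where $P$ is abelian. The principal polarization over $\calR$ (see \cite{achter-cm} for general bases) extends to $\calR^+$ by normality \cite[Proposition~I.2.7]{faltings-chai}. The map $\calR^+ \to \calA$ is proper by the valuative criterion, because a semiabelian scheme over a discrete valuation ring whose generic fiber has good reduction is abelian. It is dominant in characteristic 0 \cite{beauville}, hence surjective in every odd characteristic.

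We claim that in each odd characteristic, some ordinary point has geometrically connected fiber in $\calR^+$. The Stein factorization of $\calR^+ \times_\calA S \to S$ is finite over the normal scheme $S$, and each of its components dominates a component of $S$. The number of points in its geometric fibers therefore cannot increase under specialization \cite[Proposition~15.5.1]{ega4}. Consequently, the locus $Z \subset \calA_{\ZZ[1/2]}$ of points with geometrically connected fiber is closed. Note that $\sigma$ acts on $P$ as $-1$, so at points with automorphism group $\{\pm 1\}$, membership in $Z$ can be checked on coarse spaces.
\begin{itemize}
\item
For $g \leq 4$, the general complex fiber is connected: see \cite{verra} for $g=2$, \cite[\S 6]{donagi} for $g=3$, and \cite[\S 5]{donagi} for $g=4$. Hence $Z$ is all of $\calA$.
\item
For $g=5$, the Prym map has degree 27. Over the intermediate Jacobian of a general complex cubic threefold, this entire degree is contributed by the Fano surface of lines, which is connected \cite[Part~V]{donagi-smith}, \cite[(4.6)]{donagi}. Hence $Z$ contains these intermediate Jacobians. Their closure contains the hyperelliptic Jacobians of genus 5 \cite{collino}, and so contains all products of five complex elliptic curves. By specialization, $Z$ contains all products of five elliptic curves in characteristic $p$, and some of these are ordinary.
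\end{itemize}

Now suppose that $Y \neq U$. Over $\overline{\FF}_p$, we then obtain a connected finite \'etale cover $Y' \to \calA^\ord$ of degree greater than 1, to which a dense open substack of $\calR^+$ lifts. By normality, the whole preimage of $\calA^\ord$ in $\calR^+$ lifts to $Y'$. The lift is proper and dominant, hence surjective. Thus every ordinary fiber is disconnected, a contradiction.
\end{proof}

\section{Overview of the proof}
\label{sec:overview}

Both theorems follow from the next two lemmas. The first is proved in \S\ref{sec:averaging}, using the point counts of \S\ref{sec:point counts}; the second is proved in \S\ref{sec:generic}.

\begin{lemma} \label{L:main estimate}
For each dominant family $V$, there exists $\delta_0 \in (0, \frac12)$ such that for all $q$ with $V_{\FF_p} \to \calA_{\FF_p}$ dominant,
\[
\sum_f |n_V(f) - q^e n_Y(f)| \ll q^{d+e-\delta_0}.
\]
\end{lemma}

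\begin{lemma} \label{L:class size}
Fix $\eta \in (0,1)$. For all but $O(q^{d/2 - \eta/(g+1)})$ isogeny classes $f$, we have $m(f) \gg_\eta q^{d/2-\eta}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Part (a) follows from Lemmas~\ref{L:large p} and~\ref{L:main estimate}, since $\calY$ has $O(q^{d-1})$ points outside $\calY_U$. In (b) we have $\calY = \calA$, so
\begin{equation} \label{eq:L1}
\sum_f |n_V(f) - q^e m(f)| \ll q^{d+e-\delta_0}.
\end{equation}
Apply Lemma~\ref{L:class size} with $\eta = \delta_0/2$. Among the nonexceptional classes, any $f$ with $|n_V(f) - q^e m(f)| > q^{e-\delta_0/4} m(f)$ contributes $\gg q^{d/2+e-3\delta_0/4}$ to \eqref{eq:L1}. Hence there are $O(q^{d/2-\delta_0/4})$ such classes. For the remaining classes $n_V(f) > 0$, and (b) follows with $\delta = \delta_0/(2g+2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:prym}]
By Lemmas~\ref{L:prym} and~\ref{L:main estimate}, \eqref{eq:L1} holds for $V = \calR$ and all odd $q$. Parts (a) and (b) follow as above, using \eqref{eq:DH}.

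For (c), we may take $q$ large. Write $f = x^{2g} + a_1 x^{2g-1} + \cdots + a_g x^g + q a_{g-1} x^{g-1} + \cdots + q^g$ with $a_i \in \ZZ$. By \cite[Lemma~2.5.1]{dipippo-howe} and Honda--Tate theory, $f$ is the Weil polynomial of an abelian variety whenever $\sum_{i=1}^g |a_i| q^{-i/2} < 1$ and $p \nmid a_g$. Given $n$, put
\[
r_i = n - q^g - 1 - \sum_{j=1}^i a_j (q^{g-j}+1) \qquad (1 \leq i \leq g-1),
\]
so that $f(1) = n$ if and only if $a_g = r_{g-1}$. Choose $a_1$ to minimize $|r_1|$. For $i = 2,\dots,g-1$ in turn, choose any $a_i$ for which $|r_i| \leq \frac{1}{8g} q^{g-(i+1)/2}$; there are $\gg q^{(i-1)/2}$ options. Up to $o(1)$, the quantity $|a_i| q^{-i/2}$ is then at most $\frac14$ for $i=1$, at most $\frac12$ for $i=2$, and at most $\frac{1}{8g}$ for $i \geq 3$. Changing $a_{g-1}$ by 1 changes $a_g$ by $q+1$, so a positive proportion of the choices have $p \nmid a_g$. Thus $n = f(1)$ for
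\[
\gg q^{(g-1)(g-2)/4} = q^{d/2 - g + 1/2}
\]
isogeny classes $f$. If $n$ is not a relative class number, then all of these are exceptional in (a). This proves (c).
\end{proof}

\section{Point counts}
\label{sec:point counts}

For $X_1, X_2 \in \{X, Y, \calA\}$, let $\calW_{m,n}(X_1,X_2)$ be the stack of tuples $(A, L_1, L_2, x_1, x_2)$, where $(A,L_1,L_2)$ is a point of $\calT_{m,n}$ and $x_i$ is a point of $X_i$ over $A/L_i$. This stack is \'etale over $\calA$. We first determine its components, then count its points.

\begin{lemma} \label{L:independence}
Let $\ell_1, \ell_2$ be distinct primes, different from $p$ and greater than the degree of $X \to U$. For $X_1, X_2 \in \{X,Y\}$, the map $\calW_{\ell_1,\ell_2}(X_1,X_2) \to \calW_{\ell_1,\ell_2}(Y,Y)$ induces a bijection on geometric irreducible components.
\end{lemma}
\begin{proof}
We work over $\overline{\FF}_p$. Let $\calT$ be the ordinary locus of $\calT_{\ell_1,\ell_2}$, and let $p_i \colon \calT \to \calA^\ord$ be the map given by $A/L_i$. Put $\calT' = p_1^{-1}(U^\ord) \cap p_2^{-1}(U^\ord)$. Let $E \to U^\ord$ be the Galois closure of $X$, with group $G \subseteq \Aut(F)$, and let $G^0 \subseteq G$ be the image of $I$. Let $H \subseteq G \times G$ be the joint monodromy group of $p_1^* E$ and $p_2^* E$ over $\calT'$. The orbits of $G^0$ on $F$ are the fibers of $X \to Y$, so it suffices to show that $H \supseteq G^0 \times G^0$.

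By the involution of \S\ref{sec:hecke}, each $p_i$ is isomorphic to the forgetful map. It is thus split by a Galois cover with group $\Sp_{2g}(\FF_{\ell_1}) \times \Sp_{2g}(\FF_{\ell_2})$. This group is generated by elements of orders $\ell_1$ and $\ell_2$, neither of which divides $\#G$, so it has no nontrivial quotient in common with $G$. Hence $H$ surjects onto both factors of $G \times G$.

By Goursat's lemma, $H$ contains $H_1 \times H_2$ for some normal subgroups $H_1, H_2$ of $G$ such that
\[
p_1^* (E/H_1) \cong p_2^* (E/H_2)
\]
as covers of $\calT'$. Let $B_i \subsetneq \calA^\ord$ be the branch locus of the normalization of $\calA^\ord$ in $E/H_i$. Normalization commutes with \'etale base change, so $p_1^{-1}(B_1) = p_2^{-1}(B_2)$. That is, for any ordinary $A$ and any $L_1, L_2$,
\begin{equation} \label{eq:branch}
A/L_1 \in B_1 \quad \Longleftrightarrow \quad A/L_2 \in B_2.
\end{equation}
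The right side does not involve $L_1$. Hence if one $\ell_1$-neighbor of $A$ lies in $B_1$, then they all do. By Lemma~\ref{L:chai}, $B_1$ is empty, and then so is $B_2$ by \eqref{eq:branch}. This means that $E/H_i$ extends to a finite \'etale cover of $\calA^\ord$, that is, $H_i \supseteq G^0$.
\end{proof}

For a variety $W$ over a field, let $b(W)$ denote the sum of its geometric compactly supported Betti numbers.

\begin{lemma} \label{L:count}
There is a constant $\kappa$, independent of $p$, with the following property. Let $m,n$ each be $1$ or a prime not dividing $6p$, and let $\calW = \calW_{m,n}(X_1,X_2)$. Then
\[
\#\calW(\FF_q) = c\, q^d + O\big((mn)^\kappa q^{d-1/2}\big),
\]
where $c$ is the number of geometric irreducible components of $\calW$ fixed by Frobenius.
\end{lemma}
\begin{proof}
Put $T = \calT_{m,n} \times_\calA S$, which is finite \'etale over $S$ of degree $t \ll (mn)^d$. Transporting level structures along the two isogenies gives a $\Gamma$-equivariant map
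\[
\varphi = (\varphi_0, \varphi_1, \varphi_2) \colon T \to S^3, \qquad (A,L_1,L_2) \mapsto (A, A/L_1, A/L_2),
\]
which is finite and unramified. Let $Z$ be its reduced image and let $Z^\circ$ be the smooth locus of $Z$. When $\End(A) = \ZZ$, two isogenies of equal degree from $A$ to the same target agree up to sign. Hence $T \to Z$ is birational, and so is an isomorphism over $Z^\circ$.

We next bound the degree of the closure $\overline{Z} \subset (S^*)^3$ in the Segre embedding. Let $T^*$ be the normalization of $S^*$ in $T$ via $\varphi_0$, and let $\calL$ be the pullback of $\calO(1)$ to $T^*$. The isogenies are \'etale, so $\varphi_i^* \calO(1) \cong \calL|_T$ for each $i$. As $T^* \setminus T$ has codimension at least 2 in the normal variety $T^*$, the Segre coordinates extend to sections of $\calL^3$ on $T^*$. The Hilbert function of $\overline{Z}$ in degree $j$ is thus at most $h^0(T^*, \calL^{3j})$. Since $\calL$ is ample, this gives
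\[
\deg \overline{Z} \leq 3^d\, t \deg S^* \ll (mn)^d.
\]

Now put $W = \calW \times_\calA S$, so that $\calW = [W/\Gamma]$, and let $W^\circ$ be the dense open preimage of $Z^\circ$ in $W$. Then $W^\circ$ is isomorphic to the preimage of $Z^\circ$ under
\[
S \times (X_1 \times_\calA S) \times (X_2 \times_\calA S) \to S^3.
\]
By Definition~\ref{D:covers} and Lemma~\ref{L:large p}, this map is a fiber of one of finitely many morphisms of quasiprojective schemes over $\ZZ$, independent of $m,n$. Lemma~\ref{L:betti} therefore bounds both $b(W^\circ)$ and $b(Z \setminus Z^\circ)$ by $O((mn)^{\kappa'})$ for a constant $\kappa'$.

The number of points of $[W^\circ/\Gamma]$ is the trace of Frobenius on the $\Gamma$-invariants of the compactly supported cohomology of $W^\circ$. By Deligne's bounds on weights \cite{deligne}, it is $c\,q^d + O(b(W^\circ) q^{d-1/2})$. The fibers of $W \to Z$ have $O(t)$ points and $\dim(Z \setminus Z^\circ) < d$, so the rest of $\calW$ contributes $O(t\, b(Z \setminus Z^\circ)\, q^{d-1})$.
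\end{proof}

\section{The use of Hecke averaging}
\label{sec:averaging}

We now prove Lemma~\ref{L:main estimate}; we may assume that $q$ is large. For real functions $\phi, \psi$ on the isomorphism classes in $\calA(\FF_q)$, put
\[
\langle \phi, \psi \rangle = \sum_A \frac{\phi(A) \psi(A)}{\#\Aut(A)}, \qquad \|\phi\|_1 = \langle |\phi|, 1 \rangle, \qquad \|\phi\|_2^2 = \langle \phi, \phi \rangle.
\]
Let $\mathbf{1}_f$ be the indicator function of the class $f$. Let $r_X(A)$ and $r_Y(A)$ be the numbers of $\FF_q$-points in the fibers of $X$ and $Y$ over $A$ (both zero if $A \notin U$). The function $s = r_X - r_Y$ is bounded.

By the Lang--Weil estimate for the fibers of $V_U \to X$, the fiber of $V$ over $A \in U(\FF_q)$ has $q^e r_X(A) + O(q^{e-1/2})$ points. Also, $V$ has $O(q^{d+e-1})$ points outside $V_U$. Hence
\begin{equation} \label{eq:reduction}
\sum_f |n_V(f) - q^e n_Y(f)| \leq q^e \sum_f |\langle s, \mathbf{1}_f \rangle| + O(q^{d+e-1/2}).
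\end{equation}

Define $(T_\ell \phi)(A) = \sum_L \phi(A/L)$, where $L$ runs over the Lagrangian subgroups of $A[\ell]$ defined over $\FF_q$. The involution of $\calT_\ell$ shows that $T_\ell$ is self-adjoint. Since $A/L$ is isogenous to $A$ over $\FF_q$, we have $T_\ell \mathbf{1}_f = \mathbf{1}_f \cdot T_\ell 1$.

Put $y = q^{1/(4\kappa+2)}$, and let $T$ be the average of the operators $T_\ell$ over the primes $\ell \neq p$ in $(y, 2y]$; there are $\gg y/\log y$ such primes. Then
\[
\langle s, \mathbf{1}_f \rangle = \langle Ts, \mathbf{1}_f \rangle + \langle s \cdot (1 - T1), \mathbf{1}_f \rangle.
\]
Summing over $f$ and applying Cauchy--Schwarz, we obtain
\begin{equation} \label{eq:averaged}
\sum_f |\langle s, \mathbf{1}_f \rangle| \ll \|Ts\|_1 + \|T1 - 1\|_1 \ll q^{d/2} \big( \|Ts\|_2 + \|T1 - 1\|_2 \big).
\end{equation}

We expand the squares of the last two norms as averages over pairs $(\ell_1, \ell_2)$. For our choice of $y$, each error term arising from Lemma~\ref{L:count} is $O(y^{2\kappa} q^{d-1/2}) = O(q^d/y)$.
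\begin{itemize}
\item
For $\ell_1 \neq \ell_2$, we have
\[
\langle T_{\ell_1} r_{X_1}, T_{\ell_2} r_{X_2} \rangle = \#\calW_{\ell_1,\ell_2}(X_1,X_2)(\FF_q) \qquad (X_1, X_2 \in \{X,Y\}).
\]
The bijections of Lemma~\ref{L:independence} commute with Frobenius, so these four counts have the same main term. Hence $\langle T_{\ell_1} s, T_{\ell_2} s \rangle = O(q^d/y)$.
\item
For $\ell_1 \neq \ell_2$, the stacks $\calT_{\ell_1,\ell_2}$, $\calT_{\ell_1,1}$, $\calT_{1,\ell_2}$ and $\calT_{1,1}$ are all geometrically irreducible. Hence $\langle T_{\ell_1} 1 - 1, T_{\ell_2} 1 - 1 \rangle = O(q^d/y)$.
\item
For $\ell_1 = \ell_2 = \ell$, we have $\|T_\ell 1\|_2^2 = \#\calT_{\ell,\ell}(\FF_q) \leq (g+1)q^d + O(q^d/y)$. Since $|T_\ell s| \ll T_\ell 1$, both $\|T_\ell s\|_2^2$ and $\|T_\ell 1 - 1\|_2^2$ are $O(q^d)$.
\end{itemize}
It follows that $\|Ts\|_2^2 + \|T1-1\|_2^2 \ll q^d (\log y)/y$. By \eqref{eq:reduction} and \eqref{eq:averaged}, Lemma~\ref{L:main estimate} holds for any positive $\delta_0 < 1/(8\kappa+4)$.

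\section{The generic isogeny class}
\label{sec:generic}

It remains to prove Lemma~\ref{L:class size}. Write $f(x) = x^g h(x+q/x)$, where $h = x^g + b_1 x^{g-1} + \cdots + b_g \in \ZZ[x]$ has its roots in $[-2\sqrt{q}, 2\sqrt{q}]$, so that $b_i = O(q^{i/2})$. Put
\[
D = h(2\sqrt{q})\, h(-2\sqrt{q}) \in \ZZ, \qquad \Delta = |D \cdot \disc(h)|.
\]

Suppose for the moment that $f$ is ordinary and irreducible, with root $\pi$. Put $\tau = \pi + q/\pi$, and let $R = \ZZ[\pi, q/\pi]$ and $R^+ = \ZZ[\tau]$, with fraction fields $K$ and $K^+$. We use the following consequence of \cite[Theorem~1.3]{howe}, where $\Delta^{1/2}$ is written in terms of Frobenius angles. If the norm map from $\Pic R$ to the narrow Picard group $\Pic^+ R^+$ is surjective, then for each $\epsilon > 0$, the class $f$ contains $\gg_\epsilon \Delta^{1/2-\epsilon}$ principally polarized varieties. Their automorphisms are roots of unity in $K$, so under the same hypothesis
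\begin{equation} \label{eq:howe}
m(f) \gg_\epsilon \Delta^{1/2-\epsilon}.
\end{equation}

\begin{lemma} \label{L:norm}
With notation as above, if some odd prime $\ell$ divides $D$ to an odd power, then the norm map $\Pic R \to \Pic^+ R^+$ is surjective.
\end{lemma}
\begin{proof}
The cokernel is the quotient of the id\`ele class group of $K^+$ by the norms from $K$ and the units of the profinite completion of $R^+$. By class field theory, it suffices to find such a unit with nontrivial Artin symbol in $K = K^+(\sqrt{\tau^2-4q})$. Take a nonsquare $u \in \ZZ_\ell^\times$, placed at the primes above $\ell$. Since $D$ is the norm of $\tau^2-4q$ to $\QQ$, its symbol is $\prod_{v \mid \ell} (u, \tau^2-4q)_v = (u, D)_\ell = -1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:class size}]
We discard the following classes.
\begin{itemize}
\item
The nonordinary classes. These number $O(q^{(d-1)/2})$ by \cite[Theorem~1.2]{dipippo-howe}.
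\item
The classes for which $h$ is reducible. Those with a factor of degree $a$ number $O(q^{d/2 - a(g-a)/2})$, as one sees by counting the two factors. This is $O(q^{(d-1)/2})$.
\item
The classes for which $D = cz^2$ with $c \in \{\pm 1, \pm 2\}$ and $z \in \ZZ$. Separating the even and odd parts of $h$ gives $D = \alpha^2 - 4q\beta^2$, where $\alpha - b_g$ and $\beta - b_{g-1}$ are integers depending only on $b_1,\dots,b_{g-2}$. The condition $\beta = 0$ determines $b_{g-1}$ from the earlier coefficients. If instead $\beta \neq 0$, then by the divisor bound, the equation $\alpha^2 - cz^2 = 4q\beta^2$ has $O_\epsilon(q^\epsilon)$ solutions with $\alpha = O(q^{g/2})$, leaving that many options for $b_g$. In total we discard $O(q^{(d-1)/2})$ classes.
\item
The classes for which $\Delta < q^{d-\eta}$. For fixed $b_1,\dots,b_{g-1}$, the quantity $D \cdot \disc(h)$ is a polynomial in $b_g$ of degree $g+1$ with leading coefficient $\pm g^g$. Thus $b_g$ lies within $q^{(d-\eta)/(g+1)} = q^{g/2 - \eta/(g+1)}$ of one of its roots. We discard $O(q^{d/2-\eta/(g+1)})$ classes.
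\end{itemize}
For each remaining class, $h$ is irreducible and $\tau^2 - 4q$ is totally negative, so $f$ is irreducible. By Lemma~\ref{L:norm} and \eqref{eq:howe}, we have $m(f) \gg_\epsilon q^{(d-\eta)(1/2-\epsilon)}$. Taking $\epsilon$ small completes the proof.
\end{proof}

\section{Towards higher genera}
\label{sec:higher}

Some restriction on $g$ in Theorem~\ref{T:prym}(a) is necessary. For $g \geq 12$ we have $3g < d/2$, so there are far fewer coverings than isogeny classes. For $6 \leq g \leq 11$, which includes the genus-7 coverings of \cite{kedlaya}, we have no result. There the Prym locus has positive codimension, so one would have to average over more than $q$ neighbors, and this is well outside the range of Lemma~\ref{L:count}. The same difficulty arises for Jacobians of genus 4.

We also do not treat Prym varieties in characteristic 2, where the compactification used in Lemma~\ref{L:prym} is unavailable. Finally, our method gives no information about any one specified isogeny class. It would be of interest to decide whether, for $g=5$ and $q$ large, every geometrically simple ordinary class contains a Prym variety.

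\appendix

\section{Degrees and Betti numbers}

We record the form of the Betti number bound used in \S\ref{sec:point counts}. Throughout this appendix, we work in a fixed projective space $\PP^M$ over an algebraically closed field, and constants depend only on $M$.

\begin{lemma} \label{L:betti}
The following statements hold.
\begin{enumerate}
\item[(a)]
If $Z_1, Z_2 \subseteq \PP^M$ are zero loci of forms of degree at most $D$, then $b(Z_1 \setminus Z_2) \ll D^{M+1}$.
\item[(b)]
If $Z \subsetneq \PP^M$ is closed, reduced and equidimensional of degree at most $D$, then $Z$ and its singular locus are zero loci of forms of degree at most $MD$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By excision, it suffices to treat the closed sets $Z_1$ and $Z_1 \cap Z_2$. After multiplying by monomials and taking general linear combinations, each is the zero locus of $M+1$ forms of degree $D$. Stratify $\PP^M$ by affine spaces. Then apply Katz's bound \cite{katz}, which states that a subset of affine $N$-space cut out by $r$ equations of degree at most $D$ satisfies $b \leq 6 \cdot 2^r (rD+3)^{N+1}$.

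(b) The cones over the images of $Z$ under general linear projections to $\PP^{\dim Z + 1}$ are hypersurfaces of degree at most $D$. They cut out $Z$ as a set, and also as a scheme at each smooth point \cite[proof of Theorem~1]{mumford}. The singular locus is thus cut out by their equations together with the minors of size $M - \dim Z$ of their Jacobian matrix.
\end{proof}

Taking preimages under a fixed morphism of quasiprojective schemes, or intersecting with a fixed locally closed subscheme, changes these degree bounds by at most a constant factor. This is how the lemma is applied in the proof of Lemma~\ref{L:count}.

\end{document}
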